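\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\Ftwo}{\mathbb{F}_2}
\newcommand{\Shad}{\mathcal{S}}
\newcommand{\prim}{\mathfrak{p}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sper}{Sper}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\usepackage{hyperref}

\title{Unions of basic sets in spaces of orderings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every constructible subset of an abstract space of orderings of stability index $s \geq 2$ is a union of at most $3 \cdot 2^s - 5$ basic sets, and that more than $2^{s-2}$ may be needed. This determines the order of growth of Br\"ocker's $t$-invariant of spaces of orderings, for which the known upper bound was doubly exponential in $s$. The upper bound comes from a more general statement: any finite family of constructible sets becomes principal on each member of a cover by that many basic sets.
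\end{abstract}

\maketitle

\section{Introduction}

A set of orderings of a field is \emph{basic} if it is cut out by finitely many inequalities $a_1 > 0, \ldots, a_m > 0$, and \emph{constructible} if it is a finite union of basic sets. The orderings at which two given elements are not both negative form a constructible set that need not be basic. In this paper we determine, up to a constant factor, how many basic sets such a union can require.

We work with the abstract spaces of orderings introduced by M. Marshall \cite{Mar96}, which include the space of orderings of every formally real or preordered field; see Definition \ref{def:Space}. Two numbers measure the complexity of such a space $X$. The \emph{stability index} $s(X)$ is the least number of inequalities that suffices to define every basic set. The \emph{$t$-invariant} $t(X)$ is the least number of basic sets that suffices to write every constructible set as a union. L. Br\"ocker discovered that the second number is bounded in terms of the first \cite{Bro84a, Bro84b, Bro91}. In other words,
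\[
	\tau(s) = \sup \{ t(X) : s(X) \leq s \}
\]
is finite. One has $\tau(1) = 1$ and $\tau(2) = 2$, and Br\"ocker's bound for $s \geq 3$ is
\begin{equation}\label{eq:Brocker}
	\tau(s) \leq \binom{4^{s-1} - 2^{s-1} + 1}{2 \cdot 4^{s-2} - 2^{s-2} + 1};
\end{equation}
see \cite[Chapter IV, \S 7]{ABR96}. As far as we know, (\ref{eq:Brocker}) has remained the best published estimate, and the true growth of $\tau$ has been open.

\medskip

We prove in Theorem \ref{thm:Upper} and Proposition \ref{prop:Lower} that
\[
	2^{s-2} + 1 \leq \tau(s) \leq 3 \cdot 2^s - 5 \qquad \textup{for all } s \geq 2.
\]
For example, the bound $\tau(3) \leq 1716$ given by (\ref{eq:Brocker}) becomes $\tau(3) \leq 19$. The upper bound is a consequence of Theorem \ref{thm:Cover}. That theorem takes any finite family of constructible sets and covers $X$ by at most $3 \cdot 2^s - 5$ basic sets, on each of which every member of the family is defined by a single inequality. In Theorem \ref{thm:Rings} we deduce a bound for the real spectrum of a Noetherian ring of finite dimension.

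The $t$-invariant is one of several complexity invariants of constructible sets studied in \cite{ABR96}. The best understood is the stability index, which can be read off from the finite subspaces called \emph{fans} \cite{Bro74, Mar80}. This is the starting point for the theorem of Br\"ocker and Scheiderer on basic semialgebraic sets \cite{Bro91, Sch89}. The proof of (\ref{eq:Brocker}) also passes through fans. It expresses a constructible set by the signature of a quadratic form of dimension about $4^{s-1}$, and then lists subsets of the entries of that form, which costs a second exponential.

Finite spaces of orderings are classified, and they are easy to cover by few basic sets. The difficulty is to make these covers fit together continuously. Existential statements that hold on all finite subspaces can fail on the whole space \cite{Mar02, GlM07}. For fields, a standard tool for gluing is the compact Hausdorff space of real places, as in \cite{BB78}, but the abstract $P$-structures that imitate it need not be Hausdorff \cite{GoM00}. We use instead the image of the fans through a point in a fixed finite vector space. From these images we extract one subspace, the \emph{core}, which controls a partition of every finite subspace (Proposition \ref{prop:Blocks}). The core is locally constant on each of fewer than $2s$ strata (Proposition \ref{prop:Strata}). We color each stratum using its core, and enlarge each color class to a basic set by Br\"ocker's separation theorem.

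\subsubsection*{Notation and conventions} Signs are written additively, with $0 \in \Ftwo$ standing for ``positive'' and $1 \in \Ftwo$ for ``negative.'' All vector spaces are over $\Ftwo$. For a vector space $G$, the dual $\widehat{G} = \Hom(G, \Ftwo)$ carries the product topology, in which it is compact. Rings are commutative.

\section{Background}
\label{sec:Background}

Section \ref{subsec:Spaces} fixes the terminology for spaces of orderings. Section \ref{subsec:Finite} states the two known theorems on which our argument rests, one due to Marshall and one to Br\"ocker. General references are \cite{Mar96} and \cite[Chapters III--IV]{ABR96}.

\subsection{Spaces of orderings}
\label{subsec:Spaces}

Let $X$ be a nonempty set, and let $G$ be a vector space of functions $X \to \Ftwo$ that contains the constant function $\mathbf{1}$ and separates points. We regard $X$ as a subset of $\widehat{G}$, so that sums of points of $X$ are taken in $\widehat{G}$. For $a, b \in G$, let $D(a,b)$ be the set of $c \in G$ such that $c(x) \in \{a(x), b(x)\}$ for all $x \in X$.

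\begin{definition}\label{def:Space}
The pair $(X,G)$ is a \emph{space of orderings} if the following conditions hold.
\begin{enumerate}[(1)]
	\item If $\xi \in \widehat{G}$ satisfies $\xi(\mathbf{1}) = 1$, and $\xi$ vanishes on $D(a,b)$ whenever it vanishes on $a$ and $b$, then $\xi \in X$.
	\item If $b \in D(a_2, a_3)$ and $c \in D(a_1, b)$, then $c \in D(d, a_3)$ for some $d \in D(a_1, a_2)$.
\end{enumerate}
\end{definition}

The model example is the set of orderings of a formally real field $F$, with $G$ the space of sign functions of the elements of $F^\times$. In general $X$ is closed in $\widehat{G}$, and hence is compact and totally disconnected.

A subset of $X$ is \emph{principal} if it has the form $\{g = 0\}$ with $g \in G$, or equivalently if its indicator function lies in $G$. A \emph{basic} set is a finite intersection of principal sets, and a \emph{constructible} set is a finite union of basic sets. The constructible sets are exactly the sets that are both open and closed.

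A \emph{subspace} of $X$ is a nonempty intersection $Z$ of a family of principal sets. It is a space of orderings for the space $H$ of restrictions of elements of $G$, and $\widehat{H} \subseteq \widehat{G}$. Every finite subset of $X$ lies in a finite subspace, since the intersection of $X$ with a nonzero linear span of finitely many of its points is a subspace.

\begin{definition}\label{def:Fan}
A (finite) \emph{fan} is a finite affine subspace of $\widehat{G}$ that is contained in $X$. The \emph{stability index} $s(X)$ is the supremum of the dimensions of the fans.
\end{definition}

Any two points form a fan. When $X$ has more than one point, Definition \ref{def:Fan} agrees with the description of $s(X)$ in the introduction \cite{Bro74, Mar80}. We will only use the definition by fans.

\subsection{Finite subspaces}
\label{subsec:Finite}

Marshall proved that the finite spaces of orderings are built from one-point spaces by direct sums and group extensions. We use this result in the following form.

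\begin{theorem}[{\cite{Mar79}, \cite[Theorem 4.2.2]{Mar96}}]\label{thm:Structure}
Let $(Z,H)$ be a finite space of orderings with more than one point. Then at least one of the following holds.
\begin{enumerate}
	\item[\textup{(S)}] $Z$ is the disjoint union of two subspaces $(Z_1, H_1)$ and $(Z_2, H_2)$, and restriction is an isomorphism $H \to H_1 \times H_2$.
	\item[\textup{(E)}] There is a nonzero $\alpha \in \widehat{H}$ with $Z + \alpha = Z$, such that the image $\overline{Z}$ of $Z$ in $\widehat{H}/\langle \alpha \rangle$ is a space of orderings for $\overline{H} = \ker \alpha$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rmk:FansInCases}
In case (S) we have $\widehat{H} = \widehat{H}_1 \oplus \widehat{H}_2$. The sum of two distinct points of one $Z_i$ and a point of the other has two nonzero components, so it is not in $Z$. Hence every fan with at least four points lies in $Z_1$ or in $Z_2$.

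In case (E), the fans of $Z$ that are stable under translation by $\alpha$ are the preimages of the fans of $\overline{Z}$, and every fan of $Z$ is contained in one of them. In particular $s(Z) = s(\overline{Z}) + 1$.
\end{remark}

The second result is Br\"ocker's separation theorem, which reduces the existence of one element of $G$ with prescribed signs to finite subspaces.

\begin{theorem}[{\cite[Theorem IV.7.12]{ABR96}}]\label{thm:Separation}
Let $C_0$ and $C_1$ be disjoint constructible subsets of a space of orderings $(X,G)$. Suppose that for every finite subspace $Z$, some element of $G$ equals $0$ on $C_0 \cap Z$ and $1$ on $C_1 \cap Z$. Then some element of $G$ equals $0$ on $C_0$ and $1$ on $C_1$.
\end{theorem}

\section{Constructions for general \texorpdfstring{$X$}{X}}
\label{sec:Tools}

This section contains the three ingredients of the upper bound. Proposition \ref{prop:Extend} gives a criterion for a continuous function to agree with an element of $G$ on a basic neighborhood of a closed set. Proposition \ref{prop:Blocks} partitions a finite space according to the cores of its points, and Proposition \ref{prop:Strata} describes how the core varies in an arbitrary space. Throughout, $(X,G)$ is a space of orderings of finite stability index $s$.

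\subsection{Basic neighborhoods of closed sets}
\label{subsec:Closed}

A \emph{circuit} is a nonempty finite subset of $X$ with sum zero that is minimal with this property. Every finite subset with sum zero is a disjoint union of circuits. By linear algebra, a function from a finite subset $Y \subseteq X$ to $\Ftwo$ is the restriction of an element of $G$ if and only if it sums to zero on every circuit in $Y$.

\begin{lemma}\label{lem:Circuits}
Every circuit has at most $2^{s+1}$ points.
\end{lemma}

\begin{proof}
A circuit $\Gamma$ lies in a finite subspace $Z$, so it is enough to prove by induction on $|Z|$ that $|\Gamma| \leq 2^{s(Z)+1}$. A one-point space has no circuits. In case (S) of Theorem \ref{thm:Structure}, the minimality of $\Gamma$ forces it to lie in $Z_1$ or in $Z_2$, and we are done by induction.

In case (E), partition $\Gamma$ into nonempty parts that are minimal subject to having sum in $\{0, \alpha\}$. Each part either is a pair $\{x, x + \alpha\}$ or maps bijectively onto a circuit of $\overline{Z}$. By induction and Remark \ref{rmk:FansInCases}, each part has at most $2^{s(Z)}$ points. Among any two parts, one has sum zero or their union has sum zero. Since $\Gamma$ is minimal, there are at most two parts.
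\end{proof}

This bound lets us apply Theorem \ref{thm:Separation} to closed sets by a compactness argument.

\begin{lemma}\label{lem:ClosedSeparation}
Let $K \subseteq X$ be closed, and let $\varphi : K \to \Ftwo$ be a continuous function that sums to zero on every circuit in $K$. Then $\varphi$ is the restriction of an element of $G$.
\end{lemma}

\begin{proof}
Let $K_i = \varphi^{-1}(i)$ for $i = 0, 1$. The pairs $(C_0, C_1)$ of disjoint constructible sets with $C_i \supseteq K_i$ form a family that is directed downward and has intersection $(K_0, K_1)$. Fix $m \leq 2^{s+1}$ and $\varepsilon_1, \ldots, \varepsilon_m \in \Ftwo$ with $\sum_j \varepsilon_j = 1$. The sets
\[
	\{ (x_1, \ldots, x_m) \in C_{\varepsilon_1} \times \cdots \times C_{\varepsilon_m} : x_1 + \cdots + x_m = 0 \}
\]
are closed in $X^m$, and by the hypothesis on $\varphi$ their intersection is empty. So one of them is empty. There are finitely many choices of $m$ and the $\varepsilon_j$, so a single pair $(C_0, C_1)$ works for all of them.

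By Lemma \ref{lem:Circuits}, the function equal to $i$ on $C_i$ sums to zero on every circuit in $C_0 \cup C_1$. It therefore agrees with an element of $G$ on every finite subset of $C_0 \cup C_1$, and Theorem \ref{thm:Separation} applies.
\end{proof}

\begin{proposition}\label{prop:Extend}
Let $K \subseteq X$ be closed and let $\varphi : X \to \Ftwo$ be continuous. Suppose that
\begin{equation}\label{eq:Additive}
	\varphi(y) = \varphi(x_1) + \cdots + \varphi(x_m)
\end{equation}
whenever $y \in X$ is the sum of points $x_1, \ldots, x_m \in K$. Then there are a basic set $B \supseteq K$ and an element $g \in G$ such that $\varphi = g$ on $B$.
\end{proposition}

\begin{proof}
Taking $y \in K$ in (\ref{eq:Additive}) shows that $\varphi$ sums to zero on every circuit in $K$. By Lemma \ref{lem:ClosedSeparation}, there is $g \in G$ with $\varphi = g$ on $K$.

Let $y$ be a point of the compact set $E = \{\varphi \neq g\}$. Since $g$ is linear, (\ref{eq:Additive}) shows that $y$ is not a sum of points of $K$. So no circuit in $K \cup \{y\}$ contains $y$, and Lemma \ref{lem:ClosedSeparation} gives $h_y \in G$ that vanishes on $K$ and has $h_y(y) = 1$. Finitely many of the open sets $\{h_y = 1\}$ cover $E$. Let $B$ be the intersection of the corresponding sets $\{h_y = 0\}$.
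\end{proof}

\subsection{Shadows and cores}
\label{subsec:Cores}

Fix a continuous linear map $\pi : \widehat{G} \to A$ to a finite vector space $A$. In the application, $\pi$ records the signs of the finitely many elements of $G$ that describe the given constructible sets.

\begin{definition}\label{def:Core}
A \emph{shadow} at $x \in X$ is a linear subspace of $A$ of the form $\pi(V)$, where $V$ is a linear subspace of $\widehat{G}$ such that $x + V$ is a fan. Let $\Shad(x)$ be the set of shadows at $x$, and let $r(x) \leq s$ be the largest dimension of a shadow. The \emph{core} $T(x)$ is the intersection of the shadows at $x$ of dimension $r(x)$.
\end{definition}

The one-dimensional shadows at $x$ are the lines spanned by the nonzero vectors $\pi(y) - \pi(x)$ with $y \in X$. The definition also applies to a subspace of $X$, with the restriction of $\pi$. The shadows at a point may be fewer in the subspace.

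The partition in the next proposition plays the role of the partition of the orderings of a field by their real places, or of a $P$-structure in the sense of \cite{GoM00}. The difference is that it retains only what $\pi$ can see.

\begin{proposition}\label{prop:Blocks}
Let $(Z,H)$ be a finite space of orderings and let $\pi : \widehat{H} \to A$ be a linear map to a finite vector space.
\begin{enumerate}[\upshape (1)]
	\item\label{item:Codim} For every $x \in Z$ we have $\dim T(x) \geq r(x) - 1$.
	\item\label{item:Partition} There is a partition of $Z$ into principal sets such that any two points $x, y$ in the same part satisfy
	\[
		T(x) = T(y) \quad \textup{and} \quad \pi(x) - \pi(y) \in T(x).
	\]
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $|Z|$. Both statements are clear for a one-point space.

Suppose first that $Z$ is as in case (E) of Theorem \ref{thm:Structure}. Let $q : A \to A/\langle \pi(\alpha) \rangle$ be the quotient map, which is an isomorphism if $\pi(\alpha) = 0$. We form shadows in $\overline{Z}$ using the map induced by $q \circ \pi$, and write $\overline{x}$ for the image of $x$. By Remark \ref{rmk:FansInCases}, the spaces $q^{-1}(M)$ with $M \in \Shad(\overline{x})$ are shadows at $x$, and every shadow at $x$ is contained in one of them. So the shadows of largest dimension at $x$ are the preimages of those at $\overline{x}$. It follows that
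\[
	T(x) = q^{-1}(T(\overline{x})) \quad \textup{and} \quad r(x) - \dim T(x) = r(\overline{x}) - \dim T(\overline{x}).
\]
This proves (\ref{item:Codim}), and the preimage of the partition of $\overline{Z}$ satisfies (\ref{item:Partition}).

Now suppose that $Z$ is as in case (S), and let $x \in Z_i$. By Remark \ref{rmk:FansInCases}, the shadows at $x$ of dimension at least $2$ are the same in $Z$ as in $Z_i$. So (\ref{item:Codim}) follows by induction when $r(x) \geq 2$, and it is trivial when $r(x) \leq 1$. A principal subset of $Z_i$ is principal in $Z$, because $H = H_1 \times H_2$. To prove (\ref{item:Partition}) we may therefore partition each $Z_i$ separately. There are two cases.

If $\pi$ takes at most two values on $Z_i$, we partition $Z_i$ into the fibers of $\pi$. These are principal, since two distinct values are separated by a linear form on $A$. A point $x \in Z_i$ has no shadow of dimension at least $2$, so its shadows in $Z$ depend only on $\pi(x)$. Thus (\ref{item:Partition}) holds for these parts.

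If $\pi$ takes at least three values on $Z_i$, then every $x \in Z_i$ has two distinct one-dimensional shadows in $Z_i$. If it has no shadow of larger dimension, its core is zero both in $Z_i$ and in $Z$. Otherwise its shadows of largest dimension are the same in $Z_i$ and in $Z$. In either case the two cores agree, and we use the partition of $Z_i$ given by induction.
\end{proof}

\subsection{The stratification by cores}
\label{subsec:Strata}

We return to the space $X$. The following observation allows us to apply Proposition \ref{prop:Blocks} to it.

\begin{lemma}\label{lem:Realize}
Every finite subset $Y \subseteq X$ lies in a finite subspace $Z$ such that each point of $Y$ has the same shadows in $Z$ as in $X$.
\end{lemma}

\begin{proof}
There are finitely many pairs $(x, M)$ with $x \in Y$ and $M \in \Shad(x)$. For each pair, choose a fan through $x$ with shadow $M$. Any finite subspace containing all of these fans will do.
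\end{proof}

By Lemma \ref{lem:Realize} and Proposition \ref{prop:Blocks}(\ref{item:Codim}), the dimension of $T(x)$ is $r(x)$ or $r(x) - 1$ for every $x \in X$. We define
\[
	\nu(x) =
	\begin{cases}
		2r(x) & \textup{ if } \dim T(x) = r(x), \\
		2r(x) + 1 & \textup{ if } \dim T(x) = r(x) - 1.
	\end{cases}
\]
Note that $\nu(x)$ determines the dimension of $T(x)$.

\begin{proposition}\label{prop:Strata}
For every integer $j$, the set $\{\nu \geq j\}$ is closed in $X$, and the function $T$ is locally constant on $\{\nu = j\}$.
\end{proposition}

\begin{proof}
Let $M$ be a linear subspace of $A$. Then $M \in \Shad(x)$ if and only if there is an affine map $f : M \to \widehat{G}$ with image in $X$ such that
\[
	f(0) = x \quad \textup{and} \quad \pi(f(v)) = \pi(f(0)) + v \ \textup{ for all } v \in M.
\]
The affine maps with image in $X$ that satisfy the second condition form a closed subset of the compact space $X^M$. So $\{x : M \in \Shad(x)\}$ is closed. Since $A$ has finitely many subspaces, each $x \in X$ has a neighborhood on which $\Shad(y) \subseteq \Shad(x)$.

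Let $y$ be in this neighborhood, so that $r(y) \leq r(x)$. If $r(y) < r(x)$, then $\nu(y) \leq 2r(y) + 1 < \nu(x)$. If $r(y) = r(x)$, then the shadows of largest dimension at $y$ are among those at $x$, so $T(y) \supseteq T(x)$. In this case $\nu(y) \leq \nu(x)$, with equality only if $T(y) = T(x)$. Both assertions follow.
\end{proof}

\section{The \texorpdfstring{$t$}{t}-invariant of a space of orderings}
\label{sec:Main}

We now determine the order of growth of $\tau$. The upper bound is proved by coloring the strata of Section \ref{subsec:Strata} one at a time, and the lower bound by counting points in a finite space.

\subsection{The upper bound}
\label{subsec:Upper}

If $C$ is constructible and $B$ is basic, we say that $C$ is \emph{principal on} $B$ if $C \cap B = \{g = 0\} \cap B$ for some $g \in G$.

\begin{theorem}\label{thm:Cover}
Let $(X,G)$ be a space of orderings of stability index $s$, where $1 \leq s < \infty$, and let $C_1, \ldots, C_N$ be constructible subsets of $X$. Then $X$ is the union of at most $3 \cdot 2^s - 5$ basic sets, on each of which all of $C_1, \ldots, C_N$ are principal.
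\end{theorem}

\begin{proof}
Choose $a_1, \ldots, a_n \in G$ such that each $C_i$ is a Boolean combination of the sets $\{a_l = 0\}$. Let $\pi : \widehat{G} \to A = \Ftwo^n$ be evaluation at $a_1, \ldots, a_n$. Call a basic set $B$ \emph{good} if, for every function $f : A \to \Ftwo$, the function $f \circ \pi$ agrees on $B$ with an element of $G$. Each $C_i$ is principal on every good set, so it suffices to cover $X$ by at most $3 \cdot 2^s - 5$ good sets.

If $\pi$ takes at most two values on $X$, then $X$ itself is good. Assume that it takes at least three. Then every point has two distinct one-dimensional shadows, so $3 \leq \nu \leq 2s + 1$ on $X$.

We claim that if $S$ is a closed set on which $\nu$ is constant, and the cores of the points of $S$ have dimension $k$, then $S$ is covered by $2^k$ good sets. For each $k$-dimensional subspace $T \subseteq A$, choose a linear map $\lambda_T : A \to \Ftwo^k$ that is injective on $T$. Define a coloring
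\begin{align*}
	c : S &\to \Ftwo^k \\
	x &\mapsto \lambda_{T(x)}(\pi(x)).
\end{align*}
By Proposition \ref{prop:Strata}, the function $c$ is locally constant, so its fibers are closed in $X$. Let $K$ be one of them. We will show that $K$ lies in a good set.

Suppose that $y \in X$ is the sum of points $x_1, \ldots, x_m \in K$. By Lemma \ref{lem:Realize}, there is a finite subspace $Z$ containing $y$ and the $x_j$ in which these points have the same cores as in $X$. Partition $Z$ as in Proposition \ref{prop:Blocks}(\ref{item:Partition}). If $x_i$ and $x_j$ lie in the same part, then they have the same core $T$, and $\pi(x_i) - \pi(x_j) \in T$. They also have the same color, so $\lambda_T$ kills this difference. Hence
\begin{equation}\label{eq:SamePart}
	\pi(x_i) = \pi(x_j) \quad \textup{whenever } x_i \textup{ and } x_j \textup{ lie in the same part.}
\end{equation}

The indicator function $e$ of any part is the restriction of an element of $G$, so $e(y) = \sum_j e(x_j)$. Thus the part containing $y$ contains $x_j$ for an odd number of indices $j$, and every other part contains $x_j$ for an even number of indices. Let $v \in A$ be the common value of $\pi$ on the $x_j$ in the part of $y$. By (\ref{eq:SamePart}), for every $f : A \to \Ftwo$ we have
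\[
	\pi(y) = \sum_{j=1}^m \pi(x_j) = v \quad \textup{and} \quad \sum_{j=1}^m f(\pi(x_j)) = f(v) = f(\pi(y)).
\]
So $K$ and $f \circ \pi$ satisfy the hypothesis of Proposition \ref{prop:Extend}. Intersecting the resulting basic sets over the finitely many functions $f$, we obtain a good set containing $K$. This proves the claim.

We now cover the sets $\{\nu \geq j\}$ by descending induction on $j$. Suppose that $U$ is a finite union of good sets containing $\{\nu \geq j+1\}$. Since $U$ is open, Proposition \ref{prop:Strata} shows that $S = \{\nu \geq j\} \setminus U$ is closed, and $\nu = j$ on $S$. By the claim, we can cover $S$ with $2^r$ further good sets if $j = 2r$, and with $2^{r-1}$ if $j = 2r + 1$. As $j$ runs from $2s+1$ down to $3$, the total number of good sets is at most
\[
	1 + \sum_{r=2}^{s} (2^r + 2^{r-1}) = 3 \cdot 2^s - 5. \qedhere
\]
\end{proof}

If $C$ is principal on a basic set $B$, then $C \cap B$ is basic. So the case $N = 1$ of Theorem \ref{thm:Cover} gives the upper bound for $\tau$.

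\begin{theorem}\label{thm:Upper}
In a space of orderings of stability index at most $s$, where $1 \leq s < \infty$, every constructible set is a union of at most $3 \cdot 2^s - 5$ basic sets.
\end{theorem}

\subsection{The lower bound}
\label{subsec:Lower}

The number of sets in Theorem \ref{thm:Cover} cannot be smaller than $2^{s-1}$. Indeed, let $X$ be a fan of dimension $s$ and let the $C_i$ be its points. A nonempty basic set is an affine subspace, and if all of its points are principal on it then it has at most two points. The next proposition shows that exponentially many sets are needed even for a single constructible set.

\begin{proposition}\label{prop:Lower}
For every $s \geq 2$, there is a field whose space of orderings has stability index $s$ and contains a constructible set that is not a union of $2^{s-2}$ basic sets.
\end{proposition}

\begin{proof}
Let $k = s - 1$, let $F_0$ be a totally real number field of degree $2^k$, and let $X_0$ be its set of orderings. By weak approximation, every function $X_0 \to \Ftwo$ is a sign function. The space of orderings of $F_0((t_1)) \cdots ((t_k))$ is $X = X_0 \times \Ftwo^k$, where the second factor records the signs of $t_1, \ldots, t_k$. Its group $G$ consists of the functions
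\[
	(p, v) \mapsto u(p) + \mu(v),
\]
where $u : X_0 \to \Ftwo$ is arbitrary and $\mu$ is a linear form on $\Ftwo^k$. The points of $X_0$ are linearly independent, so a fan of $X$ lies over at most two of them. The preimage of any two points is a fan. Hence $s(X) = k + 1 = s$.

Identify $X_0$ with the set of the $2^k$ linear forms on $\Ftwo^k$, and let
\[
	C = \{ (\ell, v) \in X : \ell(v) = 0 \}.
\]
Then $|C| = 2^k + (2^k - 1) 2^{k-1} = 2^{k-1}(2^k + 1)$.

Let $B \subseteq C$ be a basic set, defined by the vanishing of functions $u_j + \mu_j$, and let $L = \bigcap_j \ker \mu_j$. Every nonempty fiber of $B$ over $X_0$ is a coset of $L$. If the fiber over $\ell$ is nonempty, then $\ell$ vanishes on this coset, and therefore on $L$. There are $2^k/|L|$ such forms $\ell$, so $|B| \leq 2^k$. It follows that at least $(2^k + 1)/2 > 2^{s-2}$ basic sets are needed to cover $C$.
\end{proof}

\section{Real spectra of Noetherian rings}
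\label{sec:Rings}

In this section we pass from residue fields to rings. The method is Br\"ocker's (see \cite{Bro91} and \cite[Chapter V]{ABR96}), and we include the argument in the form that we need.

Let $R$ be a Noetherian ring with real spectrum $\Sper R$. Here we use ordinary inequalities, so a \emph{basic open} set has the form $\{g_1 > 0, \ldots, g_m > 0\}$ with $g_l \in R$. For an ideal $I$, let $\mathcal{Z}(I) \subseteq \Sper R$ be its zero set. For a prime $\prim$, the points with support $\prim$ form the set $X_\prim$ of orderings of the residue field. It is either empty or a space of orderings.

\begin{lemma}\label{lem:Lift}
Let $C \subseteq \Sper R$ be open and constructible, and let $B$ be a basic open set with $B \cap \mathcal{Z}(I) \subseteq C$. Then there is a basic open set $B' \subseteq C$ with $B' \cap \mathcal{Z}(I) = B \cap \mathcal{Z}(I)$.
\end{lemma}

\begin{proof}
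Write $B = \{g_1 > 0, \ldots, g_m > 0\}$ and $g = g_1 \cdots g_m$, and let $z$ be the sum of the squares of a finite set of generators of $I$. The set
\[
	E = \{g_1 \geq 0, \ldots, g_m \geq 0\} \setminus C
\]
is closed and constructible, so it is a finite union of sets $E_i$, each defined by finitely many weak inequalities. On $E_i$, the vanishing of $z$ implies that of $g$. By the formal Positivstellensatz \cite[\S 4.4]{BCR98}, there are $n_i \geq 1$ and $q_i \in R$ with $g^{2n_i} \leq q_i z$ on $E_i$. After multiplying by even powers of $g$, we may assume that all $n_i$ equal the same integer $n$. With $q = \sum_i (1 + q_i^2)$ we have $g^{2n} \leq qz$ on $E$. Take $B' = B \cap \{g^{2n} - qz > 0\}$.
\end{proof}

\begin{theorem}\label{thm:Rings}
Let $R$ be a Noetherian ring of finite Krull dimension $d$. Let $s_0, \ldots, s_d$ be positive integers such that $s(X_\prim) \leq s_i$ whenever $\dim R/\prim = i$ and $X_\prim$ is nonempty. Then every open constructible subset of $\Sper R$ is a union of at most
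\[
	\sum_{i=0}^d (3 \cdot 2^{s_i} - 5)
\]
basic open sets.
\end{theorem}

\begin{proof}
Let $C$ be open and constructible, and write $b_i = 3 \cdot 2^{s_i} - 5$. We show by induction on $j \leq d$ that if $\dim R/I \leq j$, then $C \cap \mathcal{Z}(I)$ is covered by $b_0 + \cdots + b_j$ basic open subsets of $C$. The induction starts with $j = -1$ and $I = R$, and the theorem is the case $j = d$ and $I = 0$.

Let $\prim_1, \ldots, \prim_m$ be the primes containing $I$ with $\dim R/\prim_l = j$. They are minimal over $I$, and we may assume that $m \geq 1$. By Theorem \ref{thm:Upper}, each $C \cap X_{\prim_l}$ is a union of $b_j$ basic sets, some of which may be empty. Choose $e_l \notin \prim_l$ lying in all of the other $\prim_{l'}$. For any $g_1, \ldots, g_m \in R$, the element $\sum_l e_l^2 g_l$ has the same sign as $g_l$ on $X_{\prim_l}$. We can therefore combine the $m$ descriptions into basic open sets $B_1, \ldots, B_{b_j}$ whose union agrees with $C$ on every $X_{\prim_l}$.

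Let $E$ be the set of points of $\mathcal{Z}(I)$ that lie in exactly one of $C$ and $\bigcup_k B_k$. The support of a point of $E$ is not contained in any $\prim_l$, so by prime avoidance it contains an element outside $\bigcup_l \prim_l$. Since $E$ is compact in the constructible topology, a finite product $h$ of such elements vanishes on $E$, and $h \notin \bigcup_l \prim_l$.

Apply Lemma \ref{lem:Lift} to the sets $B_k \cap \{h^2 > 0\}$. We obtain $b_j$ basic open subsets of $C$ that cover the part of $C \cap \mathcal{Z}(I)$ where $h \neq 0$. The remaining part lies in $\mathcal{Z}(I + (h))$, and $\dim R/(I + (h)) \leq j - 1$, so the induction hypothesis finishes the proof.
\end{proof}

A formally real field of transcendence degree $i$ has stability index at most $i$ if the base field is real closed, and at most $i + 1$ if the base field is $\mathbb{Q}$ \cite{Bro74}. So we may take $s_i = \max(i, 1)$ when $R$ is finitely generated over $\mathbb{Z}$ or over a real closed field, archimedean or not. For these rings Theorem \ref{thm:Rings} gives fewer than $3 \cdot 2^{d+1}$ basic open sets.

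\begin{remark}\label{rmk:Constant}
Our bounds for $\tau(s)$ differ by a factor less than $12$, and we have not determined its exact value. The proof of Theorem \ref{thm:Cover} uses new colors on each stratum, while the example in Proposition \ref{prop:Lower} is a finite space. Is $\tau(s)$ always attained by a finite space of orderings?
\end{remark}

\begin{thebibliography}{GoM00}

\bibitem[ABR96]{ABR96}
Carlos Andradas, Ludwig Br\"ocker, and Jes\'us~M. Ruiz, \emph{Constructible sets in real geometry}, Ergebnisse der Mathematik und ihrer Grenzgebiete (3), vol.~33, Springer, Berlin, 1996.

\bibitem[BB78]{BB78}
Eberhard Becker and Ludwig Br\"ocker, \emph{On the description of the reduced {W}itt ring}, J. Algebra \textbf{52} (1978), 328--346.

\bibitem[BCR98]{BCR98}
Jacek Bochnak, Michel Coste, and Marie-Fran\c{c}oise Roy, \emph{Real algebraic geometry}, Ergebnisse der Mathematik und ihrer Grenzgebiete (3), vol.~36, Springer, Berlin, 1998.

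\bibitem[Br\"o74]{Bro74}
Ludwig Br\"ocker, \emph{Zur {T}heorie der quadratischen {F}ormen \"uber formal reellen {K}\"orpern}, Math. Ann. \textbf{210} (1974), 233--256.

\bibitem[Br\"o84a]{Bro84a}
Ludwig Br\"ocker, \emph{Minimale {E}rzeugung von {P}ositivbereichen}, Geom. Dedicata \textbf{16} (1984), 335--350.

\bibitem[Br\"o84b]{Bro84b}
Ludwig Br\"ocker, \emph{Spaces of orderings and semialgebraic sets}, Quadratic and Hermitian forms (Hamilton, Ont., 1983), CMS Conf. Proc., vol.~4, Amer. Math. Soc., Providence, RI, 1984, pp.~231--248.

\bibitem[Br\"o91]{Bro91}
Ludwig Br\"ocker, \emph{On basic semialgebraic sets}, Exposition. Math. \textbf{9} (1991), 289--334.

\bibitem[G{\l}M07]{GlM07}
Pawe{\l} G{\l}adki and Murray Marshall, \emph{The pp conjecture for spaces of orderings of rational conics}, J. Algebra Appl. \textbf{6} (2007), 245--257.

\bibitem[GoM00]{GoM00}
Danielle Gondard and Murray Marshall, \emph{Towards an abstract description of the space of real places}, Real algebraic geometry and ordered structures, Contemp. Math., vol.~253, Amer. Math. Soc., Providence, RI, 2000, pp.~77--113.

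\bibitem[Mar79]{Mar79}
Murray Marshall, \emph{Classification of finite spaces of orderings}, Canad. J. Math. \textbf{31} (1979), 320--330.

\bibitem[Mar80]{Mar80}
Murray Marshall, \emph{The {W}itt ring of a space of orderings}, Trans. Amer. Math. Soc. \textbf{258} (1980), 505--521.

\bibitem[Mar96]{Mar96}
Murray Marshall, \emph{Spaces of orderings and abstract real spectra}, Lecture Notes in Mathematics, vol.~1636, Springer, Berlin, 1996.

\bibitem[Mar02]{Mar02}
Murray Marshall, \emph{Open questions in the theory of spaces of orderings}, J. Symbolic Logic \textbf{67} (2002), 341--352.

\bibitem[Sch89]{Sch89}
Claus Scheiderer, \emph{Stability index of real varieties}, Invent. Math. \textbf{97} (1989), 467--483.

\end{thebibliography}

\end{document}
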